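# Optimal observation and damping sets for waves on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the best choice of a set of prescribed volume fraction $L$ on which waves are observed or damped. We first prove that every bounded domain, and every closed Riemannian manifold, contains such a set carrying a fraction arbitrarily close to $L$ of the mass of all the eigenfunctions at once. This answers the no-gap question of Privat, Trélat and Zuazua, with no assumption on the eigenfunctions or on the boundary. We then obtain the exact optimal values of the observability constant for the Schrödinger equation and of the decay rate for the underdamped wave equation. Finally we compute to first order the decay rate given by a small damping which changes sign.

## 1. Introduction and statement of the main results

Let $(X,g)$ be a closed smooth Riemannian manifold of dimension $d\ge1$ and let $\Omega$ be a non-empty open subset of $X$. We assume nothing about $\partial\Omega$. Any bounded open subset of $\mathbb R^d$ is allowed, since it lies in a flat torus. We denote by $\Lambda^2$ the Dirichlet realization of $-\Delta$ on $\Omega$, by $\lambda_1\le\lambda_2\le\dots$ the eigenvalues of $\Lambda\ge0$, and by $(\varphi_j)$ an orthonormal basis of eigenfunctions. Given $L\in(0,1)$, we are interested in the maximization of
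$$J(\omega)=\inf_{j\ge1}\int_\omega|\varphi_j|^2\,dx \quad\text{over}\quad \mathcal U_L=\{\omega\subset\Omega\text{ measurable}:\ |\omega|=L|\Omega|\}. \tag{1.1}$$
The set $\omega$ represents the region occupied by sensors or dampers. The criterion $J$ was introduced by P. Hébrard and A. Henrot [HH03] as the first order term in the decay rate of a weakly damped string. Y. Privat, E. Trélat and E. Zuazua [PTZ16] showed that it also gives the observability constant for random initial data.

If $\mathbf 1_\omega$ is replaced by the constant density $L$, then all the integrals in (1.1) are equal to $L$, and no density does better. The *no-gap problem* asks whether this value can be approached by sets. Weak approximation of the density is not enough, because $J$ is only upper semicontinuous for the weak-$*$ topology. For instance on $(0,\pi)$, the $\pi/j$-periodic set of $\mathcal U_L$ made of intervals centered at the zeros of $\varphi_j$ carries only the fraction $L-\sin(\pi L)/\pi$ of its mass, however large $j$ is.

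There is no gap in dimension one [HH03, PTZ13]. In higher dimension this is proved in [PTZ16] under two assumptions: the whole sequence $|\varphi_j|^2dx$ converges to the uniform measure, and $(\varphi_j)$ is bounded in $L^p$ for some $p>2$. Some explicit cases such as the disk are also treated there. To our knowledge the general case has remained open. Our first result settles it.

**Theorem 1.1.** *For every $\Omega$ and every $L\in(0,1)$ we have $\sup_{\omega\in\mathcal U_L}J(\omega)=L$. More precisely, for any $\eta>0$ there exists an open set $\omega\in\mathcal U_L$ such that every normalized eigenfunction $\varphi$ satisfies*
$$\Big|\int_\omega|\varphi|^2\,dx-L\Big|\le\eta .$$

Our starting point is the work of J. Royer [Ro11] on the operator $-h^2\Delta+V_1-ihV_2$. He proved that the uniform resolvent estimates do not require a sign for the absorption index $V_2$. It is enough that every trapped trajectory $x(t)$ satisfies
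$$\exists T>0,\qquad\int_0^TV_2(x(t))\,dt>0. \tag{1.2}$$
His proof uses the contradiction argument of G. Lebeau [Le96] and N. Burq [Bu02]. The point is that a semiclassical measure only feels $V_2$ through its integrals along the flow.

We apply this idea to the function $\mathbf 1_\omega-L$, which has no sign. We choose $\omega$ so that this function has small integrals along all the geodesics, and then we do not have to know where the eigenfunctions concentrate. Sets with good averages along geodesics were constructed on the flat torus, with random checkerboards, by E. Humbert, Y. Privat and E. Trélat [HPT22].

This takes care of high frequencies, and weak convergence takes care of bounded ones. In between there remains a window of frequencies which may resonate with the set, as in the example above. We deal with it by a gliding hump construction. We cut $\Omega$ into pieces which all carry little mass, and we use on these pieces such different scales that their windows are disjoint. A given frequency then resonates with at most one piece. All the pieces are relatively compact in $\Omega$, so the boundary plays no role.

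The result is an estimate for the Helmholtz equation which is uniform in the frequency. For $\lambda\ge0$, for $u\in L^2(\Omega)$ such that $\Delta u\in L^2(\Omega)$, and for a real $f\in L^\infty(\Omega)$, we set
$$\|u\|_\lambda^2=\|u\|^2+\frac{\|(\Delta+\lambda^2)u\|^2}{(1+\lambda)^2},\qquad N_\lambda(f)=\sup_{\|u\|_\lambda\le1}\Big|\int_\Omega f|u|^2dx\Big|,\qquad N(f)=\sup_{\lambda\ge0}N_\lambda(f).$$

**Theorem 1.2.** *Let $\theta:\Omega\to[0,1]$ be continuous and let $\eta>0$. There exists an open set $\omega\subset\Omega$ such that $|\omega|=\int_\Omega\theta\,dx$ and $N(\mathbf 1_\omega-\theta)\le\eta$.*

No boundary condition is imposed on $u$. Thus the sets of Theorem 1.1 also work for Neumann or Robin eigenfunctions.

Since Theorem 1.2 controls approximate solutions, it gives access to the deterministic problems for which $J$ was a substitute. Whenever we discuss the wave equation we assume that $\lambda_1>0$, which holds for bounded open subsets of $\mathbb R^d$, and we set $E(u)=\|\Lambda u\|^2+\|\partial_tu\|^2$. The observability constants are
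$$C_T^S(\omega)=\inf_{\|u\|=1}\int_0^T\!\!\int_\omega|e^{-it\Lambda^2}u|^2\,dx\,dt,\qquad C^W_T(\omega)=\inf_{E(u)=1}\int_0^T\!\!\int_\omega|\partial_tu|^2\,dx\,dt,$$
where the second infimum is over the solutions of $\partial_t^2u+\Lambda^2u=0$.

**Theorem 1.3.** *For all $T>0$ we have*
$$\sup_{\omega\in\mathcal U_L}C_T^S(\omega)=LT\qquad\text{and}\qquad \frac{LT}2-\frac L{2\lambda_1}\le\sup_{\omega\in\mathcal U_L}C_T^W(\omega)\le\frac{LT}2 .$$
*Moreover $\sup_{\omega\in\mathcal U_L}\lim_{T\to\infty}C_T^W(\omega)/T=L/2$.*

For a real $a\in L^\infty(\Omega)$ we now consider
$$\partial_t^2u+\Lambda^2u+2a(x)\partial_tu=0. \tag{1.3}$$
Let $U_a(t)$ be the corresponding group on the energy space. The decay rate is
$$\alpha(a)=-\lim_{t\to\infty}\frac{\log\|U_a(t)\|}t=\sup_{t>0}\Big(-\frac{\log\|U_a(t)\|}t\Big). \tag{1.4}$$
Given real numbers $k_-<k_+$, let $a_\omega$ be equal to $k_+$ on $\omega$ and to $k_-$ elsewhere. For $\omega\in\mathcal U_L$ its mean value is $m=Lk_++(1-L)k_-$. The problem which motivates [HH03] is to maximize $\alpha(a_\omega)$ when $k_-=0$.

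**Theorem 1.4.** *For any continuous $a:\Omega\to[k_-,k_+]$ with mean value $m$ we have*
$$\alpha(a)\le\sup_{\omega\in\mathcal U_L}\alpha(a_\omega)\le m .$$
*If $0\le m\le\lambda_1$, then $\sup_{\omega\in\mathcal U_L}\alpha(a_\omega)=m$.*

Here $k_-$ may be negative. So on any domain there are exponentially stabilizing dampings which are as negative as we wish on most of the domain. We do not determine the supremum when $m>\lambda_1$, and we do not discuss whether the suprema above are attained. On an interval, that of Theorem 1.1 is attained only for $L=1/2$ [HH03].

Our last result explains the relation between the spectral criterion and the decay rate in higher dimension. It is the only one which needs a regular boundary. We call *rays* the generalized geodesics of $\overline\Omega$ and we set
$$\sigma(a)=\inf_\varphi\int_\Omega a|\varphi|^2dx,\qquad\kappa(a)=\lim_{T\to\infty}\ \inf_{\text{rays}}\ \frac1T\int_0^Ta(x(t))\,dt .$$
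The first infimum is over all the normalized eigenfunctions. The limit exists by superadditivity.

**Theorem 1.5.** *Assume that $\overline\Omega$ is a smooth manifold with boundary, with interior $\Omega$, and that no geodesic has a contact of infinite order with $\partial\Omega$. Let $a$ be a bounded real Borel function on $\overline\Omega$, such that every ray spends a null set of times at the points of discontinuity of $a$. Then $\alpha(\varepsilon a)\le\varepsilon\kappa(a)$ for all $\varepsilon>0$, and*
$$\lim_{\varepsilon\to0^+}\frac{\alpha(\varepsilon a)}\varepsilon=\min\big(\sigma(a),\kappa(a)\big).$$
*This limit is positive if and only if $\sigma(a)>0$ and every ray satisfies (1.2) with $V_2=a$.*

This extends to any dimension the theorem of P. Freitas and E. Zuazua [FZ96] for the string, where $\sigma(a)>0$ alone gives stability for small $\varepsilon$. Earlier extensions require a spectral gap [LLR01] or a small negative part [LRZ02]. The closest results are Lebeau's formula for a fixed non-negative damping [Le96], the computation of the essential growth rate in [KT95], and the formula of [HPT19] for $\lim C_T^W/T$ on a closed manifold, where the same minimum appears.

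Throughout the paper geodesics have unit speed and $C$ denotes various constants. We say that a vector has spectrum in an interval, for a given self-adjoint operator, if it belongs to the corresponding spectral subspace.

In Section 2 we construct sets which are well distributed along the geodesics. In Section 3 we estimate $N_\lambda$ for high and for bounded frequencies. Theorems 1.2 and 1.1 are proved in Section 4. Sections 5, 6 and 7 contain the proofs of Theorems 1.3, 1.4 and 1.5.

## 2. Oscillating sets and classical trajectories

Let $B=B(x_0,r)$ be a geodesic ball and $\psi=\operatorname{dist}(x_0,\cdot)^2$. We say that $B$ is *admissible* if $3r$ is less than the injectivity radius of $X$, the closed ball of radius $3r$ is contained in $\Omega$, and $\operatorname{Hess}\psi\ge g$ on this closed ball. Since $\operatorname{Hess}\psi=2g$ at $x_0$, all the small balls centered at a given point of $\Omega$ are admissible.

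If $B$ is admissible and a geodesic segment of length at most $r$ meets $\overline B$, then on the whole segment
$$\frac{d^2}{dt^2}\psi(x(t))\ge1. \tag{2.1}$$
In particular the segment meets $B$ and $\overline B$ along intervals, and it meets each level set of $\psi$ at most twice.

We say that a bounded real Borel function $f$ on $X$ is *regular* if it vanishes outside a compact set $K\subset\Omega$, and is continuous outside a compact set $Z\subset K$ in which every geodesic spends a null set of times. For $\tau>0$ we set
$$M_\tau(f)=\sup\Big|\frac1\tau\int_0^\tau f(x(t))\,dt\Big|,$$
where the supremum is over all the geodesics of $X$.

**Proposition 2.1.** *Let $B_1,\dots,B_i$ be admissible balls and let $\tau_0$ be the smallest of their radii. Assume that $Q=B_i\setminus\bigcup_{j<i}\overline{B_j}$ is not empty, and let $\ell_*\in[0,1]$. Then there exist open sets $\omega_n\subset Q$ with $|\omega_n|=\ell_*|Q|$ such that the functions $f_n=\mathbf 1_{\omega_n}-\ell_*\mathbf 1_Q$ have the following properties.*

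*(i) They are regular, with $K=\overline{B_i}$.*

*(ii) $f_n\to0$ in $L^\infty$ weak-$*$.*

*(iii) $M_\tau(f_n)\to0$ for every $\tau\in(0,\tau_0]$.*

*Proof.* **1.** Let $\psi$ be the function associated with $B_i$. For $\ell\in[0,1]$ let $F_\ell$ be the indicator function of $(0,\ell)+\mathbb Z$. The function $F_\ell-\ell$ has a periodic primitive $G_\ell$ with $|G_\ell|\le1$. We consider the open sets
$$\omega_{n,\ell}=\{x\in Q:\ F_\ell(n\psi(x))=1\}.$$

Let $b\in L^1(Q)$. In polar coordinates we see that the image of $b\,dx$ by $\psi$ has a density $\tilde b\in L^1(\mathbb R)$. Hence
$$\int_Qb\,(\mathbf 1_{\omega_{n,\ell}}-\ell)\,dx=\int_{\mathbb R}\tilde b(s)\,G_\ell'(ns)\,ds\xrightarrow[n\to\infty]{}0, \tag{2.2}$$
uniformly in $\ell$. Indeed this follows from an integration by parts if $\tilde b\in C_0^1(\mathbb R)$, and by density in general.

The function $\ell\mapsto|\omega_{n,\ell}|$ is continuous and goes from $0$ to $|Q|$. We choose $\ell_n$ such that $\omega_n=\omega_{n,\ell_n}$ has measure $\ell_*|Q|$. Taking $b=1$ in (2.2) we get $\ell_n\to\ell_*$, and then (2.2) gives (ii).

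The discontinuities of $f_n$ lie in $\overline{B_i}$, on the spheres $\partial B_j$ and on finitely many level sets of $\psi$. By (2.1) a geodesic meets each of these at isolated times. This gives (i).

**2.** Consider a geodesic segment of length $\tau\le\tau_0$ which meets $Q$, and put $s(t)=\psi(x(t))$. The set of times spent in $Q$ is a union of at most $i$ intervals. Let $I$ be one of them.

By (2.1), the part of $I$ where $|s'|\le n^{-1/2}$ is an interval of length at most $2n^{-1/2}$. The rest of $I$ consists of at most two intervals, on which $1/s'$ is monotone, has constant sign and is bounded by $n^{1/2}$. There we write
$$F_\ell(ns(t))-\ell=\frac1{ns'(t)}\,\frac d{dt}G_\ell(ns(t)).$$
After an integration by parts, each of these two intervals contributes at most $3n^{-1/2}$. Altogether
$$M_\tau(f_n)\le\frac{8i}{\tau\sqrt n}+|\ell_n-\ell_*|,$$
which gives (iii). ∎

## 3. Estimates for high and for bounded frequencies

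We first show that at high frequency a weight without sign is controlled by its averages along the flow.

**Proposition 3.1.** *Let $f$ be regular and let $0<\tau<\operatorname{dist}(K,X\setminus\Omega)$, this distance being infinite if $\Omega=X$. Then*
$$\limsup_{\lambda\to\infty}N_\lambda(f)\le M_\tau(f)+\tau\sup|f| .$$

*Proof.* **1.** Assume that this is false. Then we can find $c>0$, a sequence $h_n\to0$ and functions $u_n$ such that $\|u_n\|_{1/h_n}\le1$ and
$$\Big|\int f|u_n|^2dx\Big|\ge M_\tau(f)+\tau\sup|f|+c. \tag{3.1}$$
With $P_n=-h_n^2\Delta-1$ we have
$$\|u_n\|\le1,\qquad P_nu_n=h_nr_n,\qquad\|r_n\|\le1+h_n .$$

We use the standard properties of semiclassical measures (see [Zw12, Chapters 5 and 14]). Real symbols $q\in C_0^\infty(T^*\Omega)$ are quantized by symmetric operators $\operatorname{Op}_h(q)$ whose kernels are compactly supported in $\Omega\times\Omega$. After extraction, there is a non-negative measure $\mu$ of mass at most $1$ such that
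$$\langle\operatorname{Op}_{h_n}(q)u_n,u_n\rangle\to\int q\,d\mu .$$
Since $P_nu_n\to0$, interior ellipticity shows that $\mu$ is carried by the unit cosphere bundle $S^*\Omega$ and that
$$\int\chi|u_n|^2dx\to\int\chi(x)\,d\mu \tag{3.2}$$
for every continuous $\chi$ with compact support in $\Omega$.

**2.** Let $\phi^t$ be the geodesic flow on $S^*X$ and $Y$ its generator, so that $\{|\xi|^2,q\}=2Yq$ on $S^*X$. For a real symbol $q$ and $Q_n=\operatorname{Op}_{h_n}(q)$ we have
$$\Big|\frac i{h_n}\langle[P_n,Q_n]u_n,u_n\rangle\Big|=\big|\langle Q_nu_n,r_n\rangle-\langle r_n,Q_nu_n\rangle\big|\le2\|Q_nu_n\|\,\|r_n\| .$$
The left-hand side goes to $2|\int Yq\,d\mu|$, and $\|Q_nu_n\|^2\to\int q^2d\mu$. Hence
$$\forall q\in C_0^\infty(S^*\Omega,\mathbb R),\qquad\Big|\int Yq\,d\mu\Big|\le\sup|q| .$$

Let $\Omega_\tau$ be the set of points at distance greater than $\tau$ from $X\setminus\Omega$. If $q$ is supported in $S^*\Omega_\tau$, we can apply this inequality to $q\circ\phi^s$ for $s\in[0,\tau]$. After integration in $s$ we obtain
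$$\forall t\in[0,\tau],\qquad\Big|\int(q\circ\phi^t-q)\,d\mu\Big|\le t\sup|q| .$$
This is a bound for the total variation of $\phi^t_*\mu-\mu$ on $S^*\Omega_\tau$. It therefore holds for all the bounded Borel functions which vanish outside this set. If such a function depends only on $x$, the average over $t\in[0,\tau]$ gives
$$\Big|\int q\,d\mu\Big|\le M_\tau(q)+\tau\sup|q| . \tag{3.3}$$

**3.** We have $M_\tau(\mathbf 1_Z)=0$. Since (3.3) also holds for all smaller values of $\tau$, the measure $\mu$ gives no mass to $\{x\in Z\}$. Thus (3.2) extends to $\chi=f$, and (3.3) with $q=f$ contradicts (3.1). ∎

Bounded frequencies only require compactness.

**Proposition 3.2.** *Let $(f_n)$ be a bounded sequence in $L^\infty(\Omega)$, supported in a fixed compact set $K\subset\Omega$, which goes to $0$ weak-$*$. Then $\sup_{\lambda\le R}N_\lambda(f_n)\to0$ for all $R\ge0$.*

*Proof.* By interior regularity, the functions $u$ such that $\|u\|_\lambda\le1$ for some $\lambda\le R$ form a bounded subset of $H^2_{\rm loc}(\Omega)$. The functions $|u|^2$ then form a relatively compact subset of $L^1(K)$. On such a set the weak-$*$ convergence of a bounded sequence is uniform. ∎

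Together these two results show that a small ball carries little mass, whatever the frequency.

**Corollary 3.3.** *For all $x_0\in\Omega$ we have $N(\mathbf 1_{B(x_0,r)})\to0$ as $r\to0$.*

*Proof.* Let $\eta>0$, let $B(x_0,r_0)$ be admissible and let $\tau=\min(r_0,\eta/2)$. For $r\le r_0$ the function $\mathbf 1_{B(x_0,r)}$ is regular. By (2.1), a segment of length $\tau$ spends a time at most $\sqrt8\,r$ in $B(x_0,r)$. Proposition 3.1 then gives $r_1>0$ and $R$ such that $N_\lambda(\mathbf 1_{B(x_0,r_1)})\le\eta$ for all $\lambda\ge R$. This remains true for $r\le r_1$ by monotonicity. For $\lambda\le R$ we use Proposition 3.2. ∎

## 4. Uniform estimate

We now put together the sets of Section 2.

*Proof of Theorem 1.2.* **1.** By Corollary 3.3 we can cover $\Omega$ by a finite or countable family of admissible balls $B_1,B_2,\dots$ such that, for all $i$, the oscillation of $\theta$ on $B_i$ is at most $\eta/3$ and
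$$N(\mathbf 1_{B_i})\le\eta/3. \tag{4.1}$$
The open sets $Q_i=B_i\setminus\bigcup_{j<i}\overline{B_j}$ are disjoint and cover $\Omega$ up to a null set. Let $\theta_i$ be the mean value of $\theta$ on $Q_i$, with $\theta_i=0$ if $Q_i$ is empty. Since $N(f)\le\|f\|_\infty$ for any $f$, we have
$$N\Big(\theta-\sum_i\theta_i\mathbf 1_{Q_i}\Big)\le\eta/3. \tag{4.2}$$

**2.** Let $\eta_i=2^{-i}\eta/3$. We construct by induction numbers $R_i$, with $R_1=0$ and $R_{i+1}\ge R_i+1$, and open sets $O_i\subset Q_i$ of measure $\theta_i|Q_i|$, such that $g_i=\mathbf 1_{O_i}-\theta_i\mathbf 1_{Q_i}$ satisfies
$$N_\lambda(g_i)\le\eta_i\qquad\text{for all }\lambda\notin(R_i,R_{i+1}). \tag{4.3}$$

Suppose that $R_i$ is known. If $Q_i$ is empty there is nothing to prove. Otherwise let $\omega_n$ and $f_n$ be given by Proposition 2.1 for $Q=Q_i$ and $\ell_*=\theta_i$. We fix $\tau\in(0,\tau_0]$ with $\tau\le\eta_i/3$. By Propositions 2.1 and 3.2 we can choose $n$ so large that
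$$\sup_{\lambda\le R_i}N_\lambda(f_n)\le\eta_i\qquad\text{and}\qquad M_\tau(f_n)\le\eta_i/3 .$$
We set $O_i=\omega_n$, so that $g_i=f_n$.

Since $|g_i|\le1$, Proposition 3.1 gives $\limsup_{\lambda\to\infty}N_\lambda(g_i)\le2\eta_i/3$. We can therefore choose $R_{i+1}\ge R_i+1$ such that $N_\lambda(g_i)\le\eta_i$ for all $\lambda\ge R_{i+1}$. This gives (4.3).

**3.** The set $\omega=\bigcup_iO_i$ is open and has measure $\int_\Omega\theta\,dx$. Let $\lambda\ge0$. There is at most one index $i$ such that $\lambda\in(R_i,R_{i+1})$. For this index we use $|g_i|\le\mathbf 1_{B_i}$ and (4.1). For the others we use (4.3). By dominated convergence,
$$N_\lambda\Big(\sum_ig_i\Big)\le\sum_iN_\lambda(g_i)\le\frac\eta3+\sum_i\eta_i\le\frac{2\eta}3 .$$
With (4.2) this gives $N_\lambda(\mathbf 1_\omega-\theta)\le\eta$. ∎

For the upper bounds we use the local Weyl law. Let $e_R(x)=\sum_{\lambda_j\le R}|\varphi_j(x)|^2$ and $\nu(R)=\int_\Omega e_R\,dx$. On the diagonal, the Dirichlet heat kernel of $\Omega$ is bounded by that of $X$, hence by $Ct^{-d/2}$ for $t\le1$. At each point of $\Omega$ it is equivalent to $(4\pi t)^{-d/2}$ as $t\to0$ (the principle of not feeling the boundary, see [Ka66]). The first fact gives $e_R\le CR^d$ for $R\ge1$. By Karamata's theorem, the second shows that $R^{-d}e_R$ converges pointwise to a constant $c_d>0$. Dominated convergence then gives, as $R\to\infty$,
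$$\nu(R)\sim c_d|\Omega|R^d\qquad\text{and}\qquad\frac1{\nu(R)}\int_\Omega b\,e_R\,dx\to\frac1{|\Omega|}\int_\Omega b\,dx\quad\text{for all }b\in L^1(\Omega). \tag{4.4}$$

*Proof of Theorem 1.1.* For $\omega\in\mathcal U_L$ we have $J(\omega)\le\nu(R)^{-1}\int_\omega e_R\,dx$, so $J(\omega)\le L$ by (4.4). A normalized eigenfunction of frequency $\lambda$ satisfies $\|\varphi\|_\lambda=1$. The rest of the statement is therefore Theorem 1.2 with $\theta=L$. ∎

## 5. Observability constants

We pass from the Helmholtz equation to the evolution equations by a classical Fourier argument.

**Lemma 5.1.** *There is an absolute constant $C_0$ with the following property. Let $A$ be self-adjoint, let $B$ be bounded and self-adjoint, and put $B(s)=e^{isA}Be^{-isA}$. Let $R>0$ and $c\in\mathbb R$. Assume that $\langle Bw,w\rangle\ge c\|w\|^2$ whenever $w$ has spectrum for $A$ in an interval of length $2R$. Then*
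$$\forall t\ge0,\qquad\int_0^tB(s)\,ds\ge ct-\frac{C_0\|B\|}R .$$

*Proof.* Let $\chi\in C_0^\infty(-1,1)$ be real and even with $\int\chi^2=1$, and put $\chi_\lambda=\chi((A-\lambda)/R)$. The function $k=|\hat\chi|^2/2\pi$ is an even probability density. By the spectral theorem and Plancherel's formula in $\lambda$,
$$\int_{\mathbb R}k(y)\langle B(y/R)w,w\rangle\,dy=\int_{\mathbb R}\langle B\chi_\lambda w,\chi_\lambda w\rangle\frac{d\lambda}R\ge c\int_{\mathbb R}\|\chi_\lambda w\|^2\frac{d\lambda}R=c\|w\|^2 .$$
We apply this to $e^{-isA}w$ and integrate over $s\in[0,t]$. Since
$$\Big\|\int_0^t\big(B(s+y/R)-B(s)\big)\,ds\Big\|\le\frac{2\|B\|\,|y|}R,$$
the result follows with $C_0=2\int|y|k(y)\,dy$. ∎

We write (1.3) as a first order system. Let $w=(w_+,w_-)$ with $w_\pm=(\Lambda u\pm i\partial_tu)/\sqrt2$. Then $\|w\|^2=E(u)$, and (1.3) becomes $i\partial_tw=(H-iB_a)w$, where
$$H=\begin{pmatrix}\Lambda&0\\0&-\Lambda\end{pmatrix},\qquad B_a=a\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.$$
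We have $\|B_a\|=2\|a\|_\infty$ and
$$\langle B_aw,w\rangle=\int_\Omega a|w_+-w_-|^2dx=2\int_\Omega a|\partial_tu|^2dx. \tag{5.1}$$

**Proposition 5.2.** *Let $(f_n)$ be a bounded sequence of real functions in $L^\infty(\Omega)$ such that $N(f_n)\to0$. Then there exists a sequence $\delta_n\to0$ such that for all $t\ge0$*
$$\Big\|\int_0^te^{is\Lambda^2}f_ne^{-is\Lambda^2}ds\Big\|+\Big\|\int_0^te^{isH}B_{f_n}e^{-isH}ds\Big\|\le\delta_n(1+t).$$

*Proof.* Let $R\ge1$ and $\lambda\ge0$. If $u$ has spectrum in $[\lambda,\lambda+2R]$ for $\Lambda$, then $\|(\Lambda^2-\lambda^2)u\|\le4R^2(1+\lambda)\|u\|$. Hence
$$\Big|\int f_n|u|^2dx\Big|\le17R^4N(f_n)\|u\|^2. \tag{5.2}$$
This applies to any $u$ with spectrum in an interval of length $2R$ for $\Lambda^2$, because $\sqrt{2R}\le2R$.

Now let $w$ have spectrum in an interval of length $2R$ for $H$. Either one of the components $w_\pm$ vanishes, or both have spectrum in $[0,2R]$ for $\Lambda$. In both cases (5.2) applies to $w_+-w_-$, and (5.1) gives $|\langle B_{f_n}w,w\rangle|\le34R^4N(f_n)\|w\|^2$.

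We apply Lemma 5.1 to $\pm f_n$ and to $\pm B_{f_n}$. Each of the two norms is at most $34R^4N(f_n)\,t+2C_0\|f_n\|_\infty/R$. It remains to let $R=R_n$ go to infinity slowly enough. ∎

*Proof of Theorem 1.3.* The solutions $e^{-it\lambda_j^2}\varphi_j$ and $e^{-it\lambda_j}\varphi_j$ show that $C_T^S\le TJ$ and $C_T^W\le TJ/2$. The upper bounds then follow from Theorem 1.1.

By Theorem 1.2 there exist $\omega_n\in\mathcal U_L$ such that $f_n=\mathbf 1_{\omega_n}-L$ satisfies $N(f_n)\to0$. Proposition 5.2 gives
$$C^S_T(\omega_n)\ge LT-\delta_n(1+T).$$

For a solution of the undamped wave equation we have
$$\|\partial_tu(t)\|^2=\tfrac12\|w(0)\|^2-\operatorname{Re}\langle e^{-2it\Lambda}w_+(0),w_-(0)\rangle .$$
Since $\|\int_0^Te^{-2it\Lambda}dt\|\le1/\lambda_1$, this gives $C_T^W(\Omega)\ge T/2-1/(2\lambda_1)$. With (5.1) and Proposition 5.2 we obtain
$$\forall T>0,\qquad C_T^W(\omega_n)\ge\frac{LT}2-\frac L{2\lambda_1}-\delta_n(1+T).$$
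The limit of $C_T^W(\omega)/T$ exists because $T\mapsto C_T^W(\omega)$ is superadditive. All the lower bounds follow as $n\to\infty$. ∎

## 6. Decay rate

We first show that the decay rate never exceeds the mean value of the damping. In smooth settings this is well known and is proved with rays [Le96]. For a measurable damping on an arbitrary open set we use a determinant instead, in the spirit of Szegő's limit theorem.

**Proposition 6.1.** *Let $a\in L^\infty(\Omega)$ be real, with mean value $\bar a$. Then $\|U_a(t)\|\ge e^{-\bar at}$ for all $t\ge0$.*

*Proof.* **1.** Let $\Pi_R$ be the spectral projection of $\Lambda$ on $[0,R]$. We claim that, for the Hilbert–Schmidt norm,
$$\|(1-\Pi_R)\,a\,\Pi_R\|_{HS}^2=o(\nu(R))\qquad\text{as }R\to\infty. \tag{6.1}$$
By (4.4), for any $b\in C_0^\infty(\Omega)$ the quotient $\|(a-b)\Pi_R\|^2_{HS}/\nu(R)$ goes to the mean value of $|a-b|^2$. By density it is thus enough to prove (6.1) with $a$ replaced by $b\in C_0^\infty(\Omega)$.

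We have $\|(\Lambda^2-\lambda_j^2)b\varphi_j\|=\|[\Delta,b]\varphi_j\|\le C(1+\lambda_j)$. Let $\delta\in(0,1)$ and $R\ge1$. For $\lambda_j\le(1-\delta)R$ we deduce $\|(1-\Pi_R)b\varphi_j\|\le C/(\delta R)$. Hence
$$\|(1-\Pi_R)\,b\,\Pi_R\|_{HS}^2\le\frac{C\nu(R)}{(\delta R)^2}+\|b\|_\infty^2\big(\nu(R)-\nu((1-\delta)R)\big).$$
We divide by $\nu(R)$, let $R\to\infty$ using (4.4), and then let $\delta\to0$. This proves (6.1).

**2.** Let $P=\Pi_R\oplus\Pi_R$. On the range of $P$, which has dimension $2\nu(R)$, we consider $V_R(t)=e^{-it(H-iPB_aP)}$. We have
$$|\det V_R(t)|=e^{-t\operatorname{tr}(PB_aP)}=\exp\Big(-2t\int_\Omega a\,e_R\,dx\Big).$$
We apply the inequality between the arithmetic and geometric means to the squares of the singular values. With (4.4) this gives
$$\frac{\|V_R(t)\|_{HS}}{\sqrt{2\nu(R)}}\ge|\det V_R(t)|^{\frac1{2\nu(R)}}\xrightarrow[R\to\infty]{}e^{-\bar at}.$$

On the other hand, Duhamel's formula reads
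$$V_R(t)P-U_a(t)P=\int_0^tU_a(t-s)(1-P)B_aP\,V_R(s)P\,ds .$$
Both groups are bounded by $e^{2\|a\|_\infty t}$ on $[0,t]$. By (6.1) the Hilbert–Schmidt norm of this difference is $o(\sqrt{\nu(R)})$. Since $\|U_a(t)P\|_{HS}\le\sqrt{2\nu(R)}\,\|U_a(t)\|$, the proposition follows. ∎

We now check that convergence for $N$ implies convergence of the propagators in operator norm.

**Proposition 6.2.** *Let $a$ and $a_n$ be real and uniformly bounded, with $N(a_n-a)\to0$. Then $\|U_{a_n}(t)-U_a(t)\|\to0$ for all $t\ge0$, and $\liminf_n\alpha(a_n)\ge\alpha(a)$.*

*Proof.* Put $W(t)=e^{itH}U_a(t)$ and $B(t)=e^{itH}B_ae^{-itH}$, and define $W_n$ and $B_n$ in the same way with $a_n$. In the strong sense we have $W'=-BW$ and $W_n'=-B_nW_n$. Let
$$G_n(t)=\int_0^t\big(B_n(s)-B(s)\big)\,ds .$$
By Proposition 5.2, $\|G_n(t)\|\to0$ uniformly on bounded intervals. A direct computation gives
$$\frac d{dt}\Big(W^{-1}(1+G_n)W_n\Big)=W^{-1}(BG_n-G_nB_n)W_n .$$
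On bounded intervals the operators $W^{\pm1}$, $W_n$, $B$ and $B_n$ are bounded uniformly in $n$. Thus $W(t)^{-1}W_n(t)\to1$ in norm, which is the first statement.

By (1.4) we then have $\liminf_n\alpha(a_n)\ge-t^{-1}\log\|U_a(t)\|$ for every $t>0$. The second statement follows as $t\to\infty$. ∎

*Proof of Theorem 1.4.* The upper bound is Proposition 6.1. The function $\theta=(a-k_-)/(k_+-k_-)$ is continuous, takes its values in $[0,1]$ and has mean value $L$. Theorem 1.2 gives sets $\omega_n\in\mathcal U_L$ with $N(a_{\omega_n}-a)\to0$, and Proposition 6.2 gives the lower bound.

Now assume that $0\le m\le\lambda_1$ and take $a=m$. If $u$ solves (1.3), then $v=e^{mt}u$ solves $\partial_t^2v+(\Lambda^2-m^2)v=0$. The quantity $\|\partial_tv\|^2+\|(\Lambda^2-m^2)^{1/2}v\|^2$ is conserved, so $\|v(t)\|$ grows at most linearly. Hence $\|U_m(t)\|\le C(1+t)e^{-mt}$, and $\alpha(m)\ge m$. ∎

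## 7. Small dampings without sign

In this section we work under the assumptions of Theorem 1.5. Let $\Sigma$ be the unit cosphere bundle over $\overline\Omega$, where covectors which correspond by reflection at the boundary are identified. The generalized geodesic flow is a continuous flow on the compact space $\Sigma$ [MS78]. We denote by $x(t,\rho)$ the ray issued from $\rho\in\Sigma$. By the assumption on $a$ and dominated convergence,
$$I_T(\rho)=\int_0^Ta(x(t,\rho))\,dt$$
is a continuous function of $\rho$.

We say that a sequence $(u_n)$ of solutions of $\partial_t^2u+\Lambda^2u=0$ is *normalized* if $E(u_n)=1$ and the initial data go weakly to $0$ in the energy space. We use the known propagation of defect measures in the following form.

**Theorem 7.1** ([Le96], [BG97], [BL01]). *(i) For any normalized sequence there exist a subsequence and a probability measure $\mu$ on $\Sigma$ such that, for all continuous $\chi$ with compact support in $\mathbb R\times\overline\Omega$,*
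$$2\iint\chi\,|\partial_tu_n|^2\,dx\,dt\to\int_\Sigma\int_{\mathbb R}\chi\big(t,x(t,\rho)\big)\,dt\,d\mu(\rho).$$
*(ii) For any $\rho\in S^*\Omega$ there is a normalized sequence for which this holds with $\mu=\delta_\rho$.*

As usual, the convergence extends to bounded Borel functions $\chi$ with compact support which are continuous almost everywhere for the limit measure.

*Proof of Theorem 1.5.* **1.** Let $c<\min(\sigma(a),\kappa(a))$. We prove by contradiction that there exists $\delta\in(0,\lambda_1)$ such that $\int a|v|^2dx\ge c\|v\|^2$ whenever $v$ has spectrum for $\Lambda$ in an interval of length $2\delta$.

If not, there are unit vectors $v_n$ with spectrum in $[z_n-\delta_n,z_n+\delta_n]$, where $\delta_n\to0$, such that $\int a|v_n|^2dx<c$. If $(z_n)$ has a bounded subsequence, then some $v_n$ is an eigenfunction, which contradicts $c<\sigma(a)$. So $z_n\to\infty$, and $u_n=2^{-1/2}\Lambda^{-1}e^{-it\Lambda}v_n$ is a normalized sequence.

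We have $\|e^{-it\Lambda}v_n-e^{-itz_n}v_n\|\le\delta_n|t|$. After extraction, Theorem 7.1 (i) therefore gives for all $T>0$
$$c\ge\lim_{n\to\infty}\int a|v_n|^2dx=\lim_{n\to\infty}\frac2T\int_0^T\!\!\int a|\partial_tu_n|^2dx\,dt=\frac1T\int_\Sigma I_T\,d\mu\ge\frac{\min I_T}T .$$
As $T\to\infty$ this contradicts $c<\kappa(a)$.

**2.** Since $\delta<\lambda_1$, a vector with spectrum for $H$ in an interval of length $2\delta$ has at most one non-zero component. By (5.1) and Lemma 5.1,
$$S_T:=\int_0^Te^{isH}B_ae^{-isH}ds\ge cT-C,$$
where $C$ does not depend on $T$. For fixed $T$, Duhamel's formula gives $e^{iTH}U_{\varepsilon a}(T)=1-\varepsilon S_T+O(\varepsilon^2)$. Hence
$$\|U_{\varepsilon a}(T)\|\le1-\varepsilon(cT-C)+O(\varepsilon^2).$$
By (1.4) we get $\liminf_{\varepsilon\to0^+}\alpha(\varepsilon a)/\varepsilon\ge c-C/T$. Letting $T\to\infty$, and then letting $c$ increase, we see that this lower limit is at least $\min(\sigma(a),\kappa(a))$.

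**3.** Let $\lambda$ be an eigenvalue of $\Lambda$, and let $\sigma_\lambda$ be the minimum of $\int a|\varphi|^2dx$ over the corresponding normalized eigenfunctions. This is an eigenvalue of the compression of $B_a$ to $\ker(H-\lambda)$. By first order perturbation of an isolated semisimple eigenvalue [Kat76, II-§2.3 and VII-§1.3], the operator $H-i\varepsilon B_a$ has an eigenvalue $\lambda-i\varepsilon\sigma_\lambda+o(\varepsilon)$. Thus $\alpha(\varepsilon a)\le\varepsilon\sigma_\lambda+o(\varepsilon)$. Since $\lambda$ is arbitrary, $\limsup_{\varepsilon\to0^+}\alpha(\varepsilon a)/\varepsilon\le\sigma(a)$.

**4.** We now fix $\varepsilon>0$, $T>0$ and $\rho\in S^*\Omega$. Let $b(t)=a(x(t,\rho))$ and let $(u_n)$ be given by Theorem 7.1 (ii). Then $(a-b)\partial_tu_n\to0$ in $L^2((0,T)\times\Omega)$. Since $\Lambda^{-1}$ is compact, we also have $\sup_t\|u_n(t)\|\to0$.

Given $\eta>0$, we choose a smooth real function $\beta$ such that $|\beta|\le\sup|a|$ and $\|\beta-b\|_{L^1(0,T)}\le\eta$. With $\gamma(t)=\exp(-\varepsilon\int_0^t\beta)$ we have
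$$(\partial_t^2+\Lambda^2+2\varepsilon a\partial_t)(\gamma u_n)=2\varepsilon\gamma\,(a-\beta)\,\partial_tu_n+(\gamma''+2\varepsilon a\gamma')\,u_n .$$
The norm of the right-hand side in $L^1(0,T;L^2(\Omega))$ is at most $C\eta+o(1)$, where $C$ does not depend on $\eta$. The energy of $\gamma u_n$ goes to $1$ at time $0$ and to $\gamma(T)^2$ at time $T$. By Duhamel's formula, $\|U_{\varepsilon a}(T)\|\ge\gamma(T)-C\eta$.

We let $\eta\to0$. Since $S^*\Omega$ is dense in $\Sigma$ and $I_T$ is continuous, we obtain $\|U_{\varepsilon a}(T)\|\ge\exp(-\varepsilon\min I_T)$. As $T\to\infty$ this gives $\alpha(\varepsilon a)\le\varepsilon\kappa(a)$. With steps 2 and 3, the formula for the limit is proved.

**5.** It remains to see that $\kappa(a)>0$ if and only if every ray satisfies (1.2). The condition is clearly necessary. For the converse we follow [Ro11, Proposition 2.3]. By compactness of $\Sigma$ and continuity of each $I_T$, there exist $T_1,c_1>0$ such that for every $\rho$ we have $I_t(\rho)\ge c_1$ for some $t\le T_1$. Such a time is at least $c_1/\sup|a|$, so we can cut any ray into consecutive segments of this kind. This gives
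$$I_T(\rho)\ge c_1\Big(\frac T{T_1}-1\Big)-T_1\sup|a|$$
for all $T$ and $\rho$. Hence $\kappa(a)\ge c_1/T_1>0$. ∎
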